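\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\epsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}
\numberwithin{equation}{section}

\begin{document}
\title{Lower tail large deviations for directed polymers:\\ existence and universality of the rate function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the lower tail of the directed polymer free energy on $\Z^d$ has a rate function at speed $n^d$, for every distribution of the weights and every $d\geq2$. The rate function is convex, solves a variational problem, and is non-trivial exactly when an integral test holds. For arbitrary bounded weights in the plane, we show that it converges at high temperature to the explicit rate function of the KPZ equation. For planar Gaussian weights, which fail the test, we find the exact rate at speed $n^2/\log n$. For the log-Gamma polymer and other log-concave models, we show that the path conditioned on the lower tail has a limiting density.
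\end{abstract}

\section{Introduction and main results}
A directed polymer is a lattice path whose law is tilted by a random environment. The two tails of its free energy are very different. One favourable path suffices to make the free energy large, but it is small only if all paths are unfavourable at once. The lower tail therefore involves the whole environment, and its rate function has been obtained only in a few exactly solvable models. For the log-Gamma polymer of Sepp\"al\"ainen \cite{S}, Claeys and Mauersberger \cite{CM} conjectured that a rate function exists at speed $n^2$, proposed a formula for it at low temperature, and suggested that other solvable polymers could be treated similarly.

In this paper we drop solvability. We determine for which weights there is a lower tail rate function, we characterize it, and we prove that at high temperature it is universal and explicit.

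\paragraph{Definition of the model.}
Let $d\geq2$ and let $\omega_v$, $v\in\Z^d$, be independent copies of a real random variable $\omega$. Paths take steps in $\{e_1,\dots,e_d\}$. Fix $\xi\in\Z^d$ with positive coordinates and put $B=\prod_i[0,\xi_i]$. The partition function and the free energy are
\begin{equation}
Z_n=\sum_{\pi:0\to n\xi}\exp\Big(\sum_{v\in\pi}\omega_v\Big),\qquad F_n=\log Z_n .
\end{equation}
The inverse temperature is absorbed in $\omega$. The log-Gamma polymer is the case where $d=2$ and $e^{-\omega}$ is Gamma distributed with parameter $2\theta$. For $u\leq v$ (coordinatewise) we also use
\[
L(u,v)=\log\sum_{\pi:u\to v}\exp\Big(\sum_{v'\in\pi\setminus\{u\}}\omega_{v'}\Big),
\]
which is superadditive: $L(u,v')\geq L(u,v)+L(v,v')$. Replacing $\log\sum\exp$ by $\max$ gives last passage percolation. Theorems \ref{thm:main}, \ref{thm:heavy} and \ref{thm:path} hold for that model too, with the same proofs.

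Write $\omega^-=\max(-\omega,0)$. If $\E\omega^-<\infty$, the superadditive ergodic theorem shows that $F_n/n$ converges almost surely to
\[f=\sup_n\tfrac1n\E L(0,n\xi)\in(-\infty,+\infty].\]
Asymptotically, the smallest possible value of $F_n/n$ is
\[x_{\min}=|\xi|_1\operatorname{ess\,inf}\omega+\sum_i\xi_i\log(|\xi|_1/\xi_i)\in[-\infty,\infty),\]
where the sum is omitted for last passage percolation.

\paragraph{Known asymptotic results.}
The upper tail has speed $n$ under exponential moments; see \cite{GS} for the log-Gamma polymer. Lower tail rate functions are known for solvable last passage models \cite{DZ,J}, the stochastic six-vertex model \cite{DLM} and $q$-deformed polynuclear growth \cite{CMR}. They are also known for the KPZ equation. Let $\mathcal Z$ solve $\partial_t\mathcal Z=\frac12\partial_y^2\mathcal Z+\mathcal Z\dot W$ with $\mathcal Z(0,\cdot)=\delta_0$. Then for $\zeta>0$,
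\begin{equation}\label{eq:Tsai}
\lim_{t\to\infty}\frac{-1}{t^2}\log\P\Big[\log\mathcal Z(2t,0)+\frac t{12}\leq-\zeta t\Big]=\Phi(\zeta),
\end{equation}
where
\begin{equation}\label{def:Phi}
\Phi(\zeta)=\frac{4}{15\pi^6}\Big((1+\pi^2\zeta)^{5/2}-1\Big)-\frac{2\zeta}{3\pi^4}-\frac{\zeta^2}{2\pi^2}.
\end{equation}
This was predicted in \cite{SMP,CGKLT} and proved by Tsai \cite{Ts}; see also \cite{CC}.

For general weights, Ben-Ari \cite{BA} and Cranston, Gauthier and Mountford \cite{CGM} found the order of the logarithm of the lower tail probability, up to multiplicative constants and under regularity assumptions on the tail of $\omega$. Their results contain an integral test for the speed $n^d$, and the speed $n^2/\log n$ for Gaussian weights in the plane. The closest results on the existence of a limit concern first passage percolation with bounded weights. Basu, Ganguly and Sly \cite{BGS2} treated the planar case for weights with a continuous density, and noted that their method should extend to higher dimensions and to last passage percolation. Verges \cite{V} proved a large deviation principle for the first passage metric, whose rate is the integral of a local cost. To our knowledge, no lower tail rate function was known to exist for a non-solvable polymer at positive temperature.

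\paragraph{Main results.}
Let $\Lambda(\lambda)=\log\E e^{\lambda\omega^-}$. The relevant condition on the weights is
\begin{equation}\label{eq:test}
\int_1^\infty\Lambda(\lambda)\,\lambda^{-\frac{2d-1}{d-1}}\,d\lambda<\infty .
\end{equation}
For $p\in\R^d$, we define the cost of the slope $p$ as
\begin{equation}\label{def:sigma}
\sigma(p)=\lim_{\delta\downarrow0}\limsup_{\ell\to\infty}\frac{-1}{\ell^d}\log\P\big[L(u,v)\leq p\cdot(v-u)+\delta\ell\text{ for all }u\leq v\text{ in }\{1,\dots,\ell\}^d\big].
\end{equation}

\begin{theorem}\label{thm:main}
Let $\omega$ have any distribution.
\begin{itemize}
\item[(i)] If \eqref{eq:test} holds, then for every $x>x_{\min}$ the limit
\[I(x)=\lim_{n\to\infty}\frac{-1}{n^d}\log\P[F_n\leq nx]\]
exists and is finite, and
\begin{equation}\label{eq:var}
I(x)=\inf\Big\{\int_B\sigma(\nabla g(z))\,dz:\ g\in C^1(B),\ g(\xi)-g(0)\leq x\Big\}.
\end{equation}
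The functions $\sigma$ and $I$ are convex, and $I(x)>0$ if and only if $x<f$.
\item[(ii)] If \eqref{eq:test} fails, then $n^{-d}\log\P[F_n\leq nx]\to0$ for every $x\in\R$.
\end{itemize}
\end{theorem}

\begin{remark}
There is no assumption on the upper tail of $\omega$, and atoms are allowed. If $-\log\P[\omega\leq-t]\sim ct^\alpha$, then \eqref{eq:test} means $\alpha>d$. For the log-Gamma polymer, $\Lambda(\lambda)=O(\lambda\log\lambda)$. Hence the limit considered in \cite[Conjecture 1.1]{CM} exists at every temperature and every level. We do not evaluate it, and so we do not decide whether the formula proposed there is correct.
\end{remark}

Our second result identifies the rate function at high temperature.

\begin{theorem}\label{thm:KPZ}
Let $d=2$ and $\xi=(1,1)$. Let $\omega$ be bounded, with mean $0$ and variance $1$, and put $\lambda_\beta=\log\E e^{\beta\omega}$. Let $I_\beta$ be the rate function for the weights $\beta\omega_v$. For every $\zeta>0$,
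\[
\lim_{\beta\downarrow0}\frac{1}{16\beta^8}\,I_\beta\Big(2\log2+2\lambda_\beta-\frac{\beta^4}{3}-4\beta^4\zeta\Big)=\Phi(\zeta),
\]
with $\Phi$ as in \eqref{def:Phi}.
\end{theorem}

\begin{remark}
We have $\Phi(\zeta)\sim\zeta^3/12$ as $\zeta\to0$, which is the Tracy--Widom tail, and $\Phi(\zeta)\sim\frac4{15\pi}\zeta^{5/2}$ as $\zeta\to\infty$. This crossover is thus shared by all bounded weights. The centering agrees with the expansion of $f$ in \cite{Na}. Theorem \ref{thm:KPZ} does not follow from the convergence of the polymer to the KPZ equation \cite{AKQ}, because we let $n\to\infty$ first. Indeed, that convergence holds for Gaussian weights, for which $I_\beta\equiv0$ by Theorem \ref{thm:main}(ii).
\end{remark}

When \eqref{eq:test} fails, the deviation is produced near the two endpoints, and the rate can be computed. Let $N_j=\binom{j+d-1}{d-1}$ be the number of $v\geq0$ with $|v|_1=j$.

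\begin{theorem}\label{thm:heavy}
Suppose that $f<\infty$ and that $-\log\P[\omega\leq-t]\sim ct^\alpha$ as $t\to\infty$, with $c>0$ and $1<\alpha\leq d$. For every $x<f$,
\[
-\log\P[F_n\leq nx]\sim c\,(f-x)^\alpha\,\frac{n^\alpha}{S_n^{\alpha-1}},\qquad S_n=2\sum_{j=0}^nN_j^{-1/(\alpha-1)} .
\]
In particular, for $d=2$ and centered Gaussian weights of variance $\beta^2$,
\[\lim_{n\to\infty}\frac{\log n}{n^2}\log\P[F_n\leq nx]=-\frac{(f-x)^2}{4\beta^2}.\]
\end{theorem}

A similar mechanism was found for first passage percolation by Cosco and Nakajima \cite{CN}, with a discrete capacity in place of $S_n^{1-\alpha}$.

Finally, we describe the path. Sample the environment conditionally on $F_n\leq nx$. Then sample a path from the polymer measure (at zero temperature, take the optimal path), and choose one of its vertices $v$ uniformly. Let $\mu_n$ be the law of $v/n$.

\begin{theorem}\label{thm:path}
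Suppose that \eqref{eq:test} holds and that $\omega$ has density $e^{-V}$, where $V\in C^2(\R)$ is convex and $\sup_{|s|\leq1}V''(\omega+s)$ has a finite exponential moment. This includes the log-Gamma polymer for all $\theta>0$. For every $x<f$, the function $I$ is differentiable at $x$, and $\mu_n$ converges weakly to a probability measure on $B$ which is absolutely continuous with respect to Lebesgue measure.
\end{theorem}

\begin{remark}
A single path occupies a curve, so the conditioned path is random on the macroscopic scale. Basu, Ganguly and Sly \cite{BGS1}, answering a question in \cite{DZ}, showed for last passage percolation that it does not concentrate near any deterministic curve. Theorem \ref{thm:path} shows that its mean occupation measure has a limit, with a density.
\end{remark}

\paragraph{Methodology.}
The function $h(v)=L(0,v)$ satisfies $L(u,v)\leq h(v)-h(u)$. On a cube where $h$ is nearly affine with slope $p$, the environment therefore has to pay the cost $\sigma(p)$. Conversely, such local inequalities can be glued along directed paths. Local costs and the selection of a good scale already appear in \cite{BGS2,V}. Here we apply these ideas to the single scalar function $h$, which gives convexity. Moreover, we find the good scale in a bounded range that does not depend on $n$. As a result the convergence is uniform over families of models, which lets us exchange the limits $n\to\infty$ and $\beta\to0$.

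Section \ref{sec:var} contains this argument in a general form. We apply it to a fixed polymer in Section \ref{sec:main} and to high temperature polymers in Section \ref{sec:KPZ}. Theorems \ref{thm:heavy} and \ref{thm:path} are proved in Sections \ref{sec:heavy} and \ref{sec:path}.

We use two inequalities for functions of independent random variables throughout. By Harris' inequality, decreasing events are positively correlated, and conditioning on one lowers the mean of an increasing function. The second is Finner's form of H\"older's inequality \cite{Fi}. Let $\vartheta_i\geq0$, and suppose that for each underlying variable, the functions $Y_i$ depending on it have total weight at most $\bar\vartheta$. Then
\begin{equation}\label{eq:Finner}
\log\E e^{\sum_i\vartheta_iY_i}\leq\sum_i\frac{\vartheta_i}{\bar\vartheta}\log\E e^{\bar\vartheta Y_i}.
\end{equation}

\section{Variational characterization of the lower tail}\label{sec:var}
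In this section we consider a sequence of models indexed by $k$. We fix a free ultrafilter on $\mathbb N$ and write $\lim_k$ for limits along it. A statement holds \emph{for large $(n,k)$} if it holds for all $n\geq n_0$ and all $k$ in a set of the ultrafilter which does not depend on $n$. In Section \ref{sec:main}, nothing will depend on $k$.

Boxes are parallel to the axes. For a box $A\subset\R^d$, we write $nA$ also for the set of its lattice points, and for $g:A\to\R$ we put $g_n(v)=ng(v/n)$. A cube of side $\ell$ is a translate of $\{1,\dots,\ell\}^d$ in $\Z^d$. For such a cube $Q$, let $Q^\delta$ be the set of its points at distance at least $\delta\ell/2$ from $\Z^d\setminus Q$, and let $nz_Q$ be its lowest corner. For a function $h$ on the lattice, $\nabla h$ is the vector of forward differences $\partial_ih$. We say that $h$ is \emph{$\gamma$-flat on $Q$ with slope $p$} if
\[\min_{c\in\R}\ \avg_{v\in Q}|h(v)-p\cdot v-c|\leq\gamma\ell .\]

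\subsection{Assumptions}
Each model has an environment of independent real variables. To each lattice box $S$ it attaches a subset of these variables, generating a $\sigma$-algebra $\cF_S$, and disjoint boxes receive disjoint subsets. It also has random variables $F_n$ and $U_S(u,v)\in[-\infty,\infty)$ for $u,v\in S$. The following data do not depend on $k$: a box $B$, points $z_0,z_1\in B$, a number $x$, a closed convex cone $\cC\subset\R^d$, and a field $b(z)=\phi(z)c_0$ with $\phi\in C(B)$ and $c_0\in\cC$.

Let $B_\e,z_0^\e,z_1^\e$ be the images of $B,z_0,z_1$ under the homothety of ratio $1-\e$ about the center of $B$. For a cube $Q$ of side $\ell$, define
\[E(Q,p,\delta)=\{U_Q(u,v)\leq p\cdot(v-u)+\delta\ell\text{ for all }u,v\in Q^\delta\}.\]
Let $\cE_{\ell,\delta}(A,g,b)$ be the event that
\[U_S(u,v)\leq g_n(v)-g_n(u)-b(u/n)\cdot(v-u)+\delta\ell\]
for all cubes $S\subset nA$ of side $\ell$ and all $u,v\in S$.

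\subsubsection*{Conditions on the models}
\begin{itemize}
\item[(A1)] $U_S(u,v)$ is $\cF_S$-measurable and is increasing in $S$ and in the environment. The joint law of these variables is translation invariant. If $U_S(u,v)>-\infty$, then $c\cdot(v-u)\geq0$ for all $c\in\cC$.
\item[(A2)] For each Lipschitz $g$ and $\eta>0$ there is $\delta>0$ such that, for every large $\ell$ and for large $(n,k)$, the following hold. With $A=[0,1]^d$,
\[\P\big[U_{nA}(u,v)\leq g_n(v)-g_n(u)+\eta n\text{ for all }u,v\in nA\big]\geq\tfrac12\P[\cE_{\ell,\delta}(A,g,0)].\]
If $g(z_1)-g(z_0)+\eta\leq x$, then $\P[F_n\leq nx]\geq\frac12\P[\cE_{\ell,\delta}(B,g,b)]$.
\item[(A3)] For all $M,\eta>0$ there are $\e\in(0,\eta)$ and $r,C_0>0$ such that, for each $\tau>0$, there are $C_1>0$ and random functions $h:nB_{\e/2}\to\R$ satisfying (a)--(c). Properties (a) and (b) are required for large $(n,k)$, on the event $F_n\leq nx$, and outside an event of probability at most $e^{-Mn^d}$.
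\begin{itemize}
\item[(a)] $|h|\leq C_0n$. Moreover, $h\geq-\eta n$ within distance $rn$ of $nz_0^\e$, and $h\leq(x+\eta)n$ within distance $rn$ of $nz_1^\e$.
\item[(b)] $\sum_v|\nabla h(v)|\leq C_1n^d$ and $\sum_v(\dist(\nabla h(v),\cC)-C_1)_+\leq\tau n^d$.
\item[(c)] For all $R_1,\delta,M'>0$ there is $\gamma>0$ with the following property, for every large $\ell$ and for large $(n,k)$. Each cube $Q\subset nB_{\e/2}$ of side $\ell$ carries an event $\mathcal B_Q\in\cF_Q$ of probability at most $e^{-M'\ell^d}$. If $h$ is $\gamma$-flat on $Q$ with slope $p$, $|p|\leq R_1$, then $\mathcal B_Q\cup E(Q,p-b(z_Q),\delta)$ occurs.
\end{itemize}
\end{itemize}
We set
\begin{gather}
r_\ell(p,\delta)=\lim_k\frac{-1}{\ell^d}\log\P[E(Q,p,\delta)],\qquad\sigma(p)=\sup_{\delta>0}\liminf_{\ell\to\infty}r_\ell(p,\delta),\label{def:sigma2}\\
J(y)=\inf\Big\{\int_B\sigma(\nabla g-b):\ g\in C^1(B),\ g(z_1)-g(z_0)\leq y\Big\}.
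\end{gather}
By (A1),
\begin{equation}\label{eq:incl}
E(Q,p,\delta)\subset E(Q,p'+c,\delta')\qquad\text{if }c\in\cC\text{ and }\delta'\geq\delta+d|p-p'| .
\end{equation}
Hence $\sigma:\R^d\to[0,\infty]$ is lower semicontinuous, and $\sigma(p+c)\leq\sigma(p)$ for $c\in\cC$.

\begin{proposition}\label{prop:var}
Assume (A1)--(A3). Then $\sigma$ and $J$ are convex. The function $\sigma$ does not change if $\liminf$ is replaced by $\limsup$, or $Q^\delta$ by $Q$, in its definition. If $x_-<x<x_+$, $a<J(x_+)$ and $a'>J(x_-)$, then
\begin{equation}\label{eq:twosided}
e^{-a'n^d}\leq\P[F_n\leq nx]\leq e^{-an^d}\qquad\text{for large }(n,k).
\end{equation}
\end{proposition}
The rest of this section is the proof.

\subsection{Convexity and the lower bound}
\begin{lemma}\label{lem:cover}
Let $g$ be Lipschitz, $b'\in\{0,b\}$, $\delta>0$, $0<\rho<1/3$, and $\delta'=\rho\min(1,\delta/4)$. Suppose that the box $A$ is a finite union of closed convex sets $D_i$ with non-empty interiors, and that $|\nabla g-b'-p_i|\leq\delta/(2d)$ almost everywhere on $D_i$. For every large $\ell$ and for large $(n,k)$,
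\[\frac{-1}{n^d}\log\P[\cE_{\lfloor\rho\ell\rfloor,\delta}(A,g,b')]\leq(1-3\rho)^{-d}\sum_i|D_i|\,r_\ell(p_i,\delta')+\rho .\]
\end{lemma}
\begin{proof}
Consider the overlapping cubes $Q$ of side $\ell$ with lowest corner in $\lceil(1-3\rho)\ell\rceil\Z^d$. Impose $E(Q,p_i,\delta')$ whenever the convex hull of $Q$ meets $nD_i$. By Harris' inequality, the intersection of these events satisfies the stated bound.

Every cube $S\subset nA$ of side $\ell'=\lfloor\rho\ell\rfloor$ lies in some $Q^{\delta'}$. For $u,v\in S$ and large $n$, integration along the segment $[u,v]$ gives
\[g_n(v)-g_n(u)-b'(u/n)\cdot(v-u)\geq\min_ip_i\cdot(v-u)-\delta\ell'/2,\]
where $i$ runs over the indices for which $nD_i$ meets the segment. For each such $i$ we imposed $U_S(u,v)\leq p_i\cdot(v-u)+\delta'\ell$, and $\delta'\ell\leq\delta\ell'/2$. So the intersection is contained in $\cE_{\ell',\delta}(A,g,b')$.
\end{proof}

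We combine this lemma with (A2) three times, letting $\rho\to0$ at the end.

First take $A=[0,1]^d$, $g(z)=p\cdot z$, and a large $\ell$ with $r_\ell(p,\delta')\leq\sigma(p)+\rho$. For every $\eta>0$ we find
\[\limsup_{n\to\infty}\lim_k\frac{-1}{n^d}\log\P\big[U_{nA}(u,v)\leq p\cdot(v-u)+\eta n\text{ for all }u,v\in nA\big]\leq\sigma(p).\]
This proves the assertion about the definition of $\sigma$. In particular, we may now replace $r_\ell(p_i,\delta')$ by $\sigma(p_i)+\rho$ in Lemma \ref{lem:cover}.

Next let $p=sp_1+(1-s)p_2$ with $0<s<1$. There is a continuous function $g$, uniformly within $\eta$ of $p\cdot z$, whose gradient alternates between $p_1$ and $p_2$ on thin slabs orthogonal to $p_1-p_2$. The two families of slabs fill fractions of $[0,1]^d$ arbitrarily close to $s$ and $1-s$. Taking the slabs as the $D_i$, we get $\limsup_\ell r_\ell(p,3\eta)\leq s\sigma(p_1)+(1-s)\sigma(p_2)$. Thus $\sigma$ is convex, and so is $J$.

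Finally, choose $g\in C^1(B)$ with $g(z_1)-g(z_0)\leq x_-$ and $\int_B\sigma(\nabla g-b)<a'$. Divide $B$ into small boxes $D_i$. Let $p_i$ be the value of $\nabla g-b$ at a point of $D_i$ where $\sigma(\nabla g-b)$ does not exceed its mean over $D_i$. The second part of (A2) gives the lower bound in \eqref{eq:twosided}.

\subsection{Selection of a scale}
The next lemma is a form of quantitative differentiation. A grid cube of side $\ell$ is a cube with lowest corner in $\ell\Z^d$. We write $m(Q)=\avg_Q\nabla h$.

\begin{lemma}\label{lem:scale}
For $C_1,\kappa,\gamma>0$ there are integers $q,H\geq2$ with the following property. Let $\ell_0\geq1$ and $\ell_j=q^j\ell_0$. Let $\Omega$ be a finite union of grid cubes of side $\ell_H$, and suppose that $\sum_\Omega|\nabla h|\leq C_1n^d$. Then for some $1\leq j\leq H$, all grid cubes $Q\subset\Omega$ of side $\ell_j$, apart from a family of total volume at most $\kappa n^d$, are such that $|m(Q)|\leq2C_1/\kappa$ and $h$ is $\gamma$-flat on $Q$ with slope $m(Q)$.
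\end{lemma}
\begin{proof}
Put $R_1=2C_1/\kappa$. Divide a cube $Q$ of side $\ell$ into $q^d$ equal cubes $Q'$. We claim that if $q$ is large and $\gamma'$ is small, then
\begin{equation}\label{eq:twoscale}
\avg_Q|\nabla h|\leq R_1,\qquad\avg_{Q'}|m(Q')-m(Q)|\leq\gamma'
\end{equation}
imply that $h$ is $\gamma$-flat on $Q$ with slope $m(Q)$. Otherwise, take counterexamples with $q\to\infty$ and $\gamma'\to0$. View $\ell^{-1}(h(v)-m(Q)\cdot v-c)$ as a piecewise constant function on the unit cube, with $c$ chosen to make its mean zero. These functions have bounded total variation, so they are precompact in $L^1$. Their gradients, tested against a smooth function, are $O(\gamma'+R_1/q)$. Hence they tend to $0$ in $L^1$, which is a contradiction.

Let $\psi(p)=\sqrt{1+|p|^2}$, and let $T_j=\sum_Q\ell_j^d\psi(m(Q))$, summed over the grid cubes of side $\ell_j$ in $\Omega$. By Jensen's inequality, $T_j$ decreases with $j$. Also $T_0-T_H\leq C_1n^d$, since $1\leq\psi(p)\leq1+|p|$. Choose $j$ with $T_{j-1}-T_j\leq C_1n^d/H$. By strict convexity, there is $c=c(R_1,\gamma')>0$ such that
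\[\psi(p')-\psi(p)-\nabla\psi(p)\cdot(p'-p)\geq c\,(|p'-p|-\gamma'/2)\qquad\text{for }|p|\leq R_1,\ p'\in\R^d.\]
A cube of side $\ell_j$ which satisfies the first condition in \eqref{eq:twoscale} but not the second therefore contributes at least $c\gamma'\ell_j^d/2$ to $T_{j-1}-T_j$. For large $H$, these cubes have total volume at most $\kappa n^d/2$. By Markov's inequality, so do the cubes which violate the first condition.
\end{proof}

\subsection{The upper bound}
We may assume $0<a<J(x_+)$. Apply (A3) with $M=a$ and a small $\eta$. Decrease $r$ so that $r<\eta$ and the $2r$-neighbourhood of $B_\e$ lies in $B_{\e/2}$. Let $\chi$ be a smooth probability density supported in $\{|z|\leq r/2\}$. Let $\mathcal K$ be the set of functions $g=\chi*g_0$ on $B_\e$ with $|g_0|\leq C_0$ and $g(z_1^\e)-g(z_0^\e)\leq x+2\eta$. It is compact in $C^1(B_\e)$.

Given $g\in\mathcal K$, dilate its graph by $(1-\e)^{-1}$ to obtain a function on $B$. Then add $s\,c_0\cdot z$, where $s$ is the supremum of the difference between $\phi$ and the function $\chi*\phi$ transported to $B$. Since $s\to0$ as $\eta\to0$, the result is admissible for $J(x_+)$ when $\eta$ is small. As $\sigma$ decreases along $\cC$, we obtain for small $\eta$
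\[\int_{B_\e}\sigma(\nabla g-\chi*b)\geq(1-\eta)^dJ(x_+)>a\qquad\text{for all }g\in\mathcal K.\]
Let $\sigma_R(p)=\inf_{p'}(\sigma(p')+R|p-p'|)$, or $\sigma_R=R$ if $\sigma\equiv\infty$. These functions are convex and $R$-Lipschitz, decrease along $\cC$, and increase to $\sigma$ as $R\to\infty$. By monotone convergence and compactness, we can fix $R$ such that
\begin{equation}\label{eq:Dini}
\int_{B_\e}\sigma_R(\nabla g-\chi*b)>a\qquad\text{for all }g\in\mathcal K .
\end{equation}

We now choose the remaining parameters. Take $\tau=\eta/R$, which determines $C_1$ and $h$. Put
\[C_2=\sigma_R(0)+R\|b\|_\infty+RC_1,\qquad\kappa=\eta/C_2,\qquad R_1=2C_1/\kappa .\]
Since $\sigma\geq\sigma_R$, we can cover $\{|p|\leq R_1+\|b\|_\infty\}$ by finitely many balls $\{|p-p_i|<\delta_i/d\}$ such that $\delta_i<\eta/R$ and $\liminf_\ell r_\ell(p_i,2\delta_i)>\sigma_R(p_i)-\eta$. Take $\gamma$ from (A3)(c), with $\delta=\min\delta_i$ and $M'=1+\max\sigma_R(p_i)$. Then take $q,H$ from Lemma \ref{lem:scale}, and finally a large $\ell_0$.

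For a grid cube $Q\subset nB_{\e/2}$ of side $\ell\in\{\ell_1,\dots,\ell_H\}$, let
\[Y_Q=\max\{\sigma_R(p_i):\ \mathcal B_Q\cup E(Q,p_i,2\delta_i)\text{ occurs}\},\qquad\max\emptyset=0 .\]
At each scale these variables are independent. The $i$-th event has probability at most $2e^{-\ell^d(\sigma_R(p_i)-\eta)}$. As $\ell_0$ is large, it follows that for large $(n,k)$,
\begin{equation}\label{eq:YQ}
\E e^{\ell^dY_Q}\leq e^{2\eta\ell^d}.
\end{equation}

Suppose that (a) and (b) hold. Let $\Omega$ be the union of the grid cubes of side $\ell_H$ which meet the $rn$-neighbourhood of $nB_\e$, and let $\ell=\ell_j$ be given by Lemma \ref{lem:scale}. By (a), the convolution $g$ of $\chi$ with $z\mapsto h(\lfloor nz\rfloor)/n$ belongs to $\mathcal K$. Let $m(z)=m(Q)$ when $\lfloor nz\rfloor\in Q$. Comparing derivatives of $g$ with differences, and using the first bound in (b), we get $\nabla g=\chi*m+O(\ell/n)$ uniformly on $B_\e$. By \eqref{eq:Dini} and Jensen's inequality,
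\[\sum_Q\ell^d\sigma_R\big(m(Q)-b(z_Q)\big)\geq(a-\eta)n^d\]
for large $n$. Since $\sigma_R(p)\leq\sigma_R(0)+R\dist(p,\cC)$ and the distance to $\cC$ is convex,
\[\sigma_R\big(m(Q)-b(z_Q)\big)\leq C_2+R\avg_Q(\dist(\nabla h,\cC)-C_1)_+ .\]
So the exceptional cubes of Lemma \ref{lem:scale} contribute at most $(C_2\kappa+R\tau)n^d=2\eta n^d$ to the sum. For all other cubes, (c) and \eqref{eq:incl} give $\sigma_R(m(Q)-b(z_Q))\leq Y_Q+\eta$. Therefore, at one of the $H$ scales,
\[\sum_Q\ell^dY_Q\geq(a-3\eta-|B|\eta)n^d .\]
By \eqref{eq:YQ} and Chebyshev's inequality,
\[\P[F_n\leq nx]\leq e^{-an^d}+He^{-(a-3\eta-3|B|\eta)n^d}.\]
Since $a<J(x_+)$ and $\eta$ are arbitrary, Proposition \ref{prop:var} follows.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
\subsection{Averaging over random paths}
The function $\bar\Lambda(\lambda)=\Lambda(\lambda)/\lambda$ is non-decreasing. By a change of variables, for any $\mu>0$, \eqref{eq:test} is equivalent to
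\begin{equation}\label{eq:test2}
\int_0^1\bar\Lambda(\mu s^{1-d})\,ds<\infty .
\end{equation}

\begin{lemma}\label{lem:connect}
Assume \eqref{eq:test}, and let $C_*,c,M>0$. There is $C$ such that the following hold.
\begin{itemize}
\item[(i)] Let numbers $\vartheta_v\geq0$ be divided into groups $j=0,\dots,R$. Suppose that group $j$ has sum at most $2$ and members at most $C_*(1+j)^{1-d}$. Then $\P[\sum\vartheta_v\omega_v^-\geq y]\leq e^{-My^d}$ for $y\geq C(R+1)$.
\item[(ii)] If $\min_iv_i\geq c|v|_1>0$, then $\P[L(0,v)-\omega_0^-\leq-y]\leq e^{-My^d}$ for $y\geq C|v|_1$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Take $\lambda=2My^{d-1}$. By \eqref{eq:test2}, if $C$ is large,
\[\sum_v\Lambda(\lambda\vartheta_v)\leq2\lambda\sum_{j=0}^R\bar\Lambda\big(\lambda C_*(1+j)^{1-d}\big)\leq2\lambda y\int_0^{(R+1)/y}\bar\Lambda(2MC_*s^{1-d})\,ds\leq\frac{\lambda y}2 .\]
Chebyshev's inequality gives the claim.

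(ii) Choose $z$ uniformly in $\prod[v_i/3,2v_i/3]$, and follow a directed lattice path which stays within bounded distance of the broken line $0\to z\to v$. The directions of both segments have bounded densities on the sphere. So the probability $\vartheta_u$ of visiting $u$ is at most $C(1+j)^{1-d}$, where $j=\min(|u|_1,|v-u|_1)$. The free energy is at least the weight of any one path, hence $L(0,v)-\omega_0^-\geq-\sum\vartheta_u\omega_u^-$. Now apply (i).
\end{proof}

The next lemma isolates the effect of the endpoints. For $R<n/2$, put
\[\Xi_R=\sum_{j=0}^R\frac1{N_j}\sum_{v\geq0,\ |v|_1=j}\big(\omega_v^-+\omega_{n\xi-v}^-\big).\]

\begin{lemma}\label{lem:ends}
Suppose that $\Lambda$ is finite on $(0,\infty)$, and let $y<f$. For every small $\rho>0$ there is $c>0$ such that $\P[F_n\leq ny-\Xi_{\lfloor\rho n\rfloor}]\leq e^{-cn^d}$ for large $n$.
\end{lemma}
\begin{proof}
Fix $y'\in(y,f)$. Choose an integer $q$ with $\E L(0,q\xi)>qy'$, and then $t>0$ with $\log\E e^{-tL(0,q\xi)}\leq-tqy'$. Put $R=\lfloor\rho n\rfloor$ and $m=\lfloor(n-2R)/q\rfloor$.

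The draws from a P\'olya urn, started with one ball of each of $d$ colours, form a directed path. Its position after $j$ steps is uniform on the $N_j$ possible points. Let $u,u'$ be the endpoints of two independent such paths of length $R$. Go from $0$ to $u$ along the first one. Pass through the points $u+iq\xi$, $i\leq m$. Continue to $n\xi-u'$ along a lattice approximation of a straight segment, and finish along the second urn path, reversed. Using superadditivity and averaging over the urns, we get $F_n\geq-\Xi_R+\Sigma_1-\Sigma_2$, where
\[\Sigma_1=\frac1{N_R}\sum_u\sum_{i<m}L\big(u+iq\xi,u+(i+1)q\xi\big),\qquad\Sigma_2=\sum_v\vartheta_v\omega_v^- ,\]
and $\vartheta_v$ is the probability that the straight part visits $v$.

We have $\sum\vartheta_v\leq CR$. The point of the segment with a given coordinate sum is a fixed translate of $(1-s)u-su'$, for a fixed $s\in[0,1]$. One of the two coefficients is at least $1/2$, so $\vartheta_v\leq C/N_R$. Also, each weight enters a bounded number of terms of $\Sigma_1$. Thus \eqref{eq:Finner} applies to both sums with $\bar\vartheta=CR^{1-d}$, and gives
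\[\log\E e^{-t\Sigma_1/\bar\vartheta}\leq-tmqy'/\bar\vartheta,\qquad\log\E e^{\Sigma_2/\bar\vartheta}\leq CR\Lambda(1)/\bar\vartheta .\]
The constants do not depend on $\rho$. For small $\rho$, Chebyshev's inequality yields $\P[\Sigma_1-\Sigma_2\leq ny]\leq2e^{-cn/\bar\vartheta}$.
\end{proof}

\subsection{Verification of (A1)--(A3)}
Assume \eqref{eq:test}. For use in Section \ref{sec:path}, we allow an external field $\phi\in C(B)$. We write $F_n^\phi$ and $L^\phi$ for the free energies with weights $\omega_v+\phi(v/n)$. We apply Proposition \ref{prop:var} to $F_n^\phi$ and any $x\in\R$, with
\[z_0=0,\qquad z_1=\xi,\qquad\cC=[0,\infty)^d,\qquad c_0=(1,\dots,1).\]
Let $\cF_S$ be generated by the weights in $S$. Let $U_S(u,v)=L(u,v)$ if $u\leq v$, and $-\infty$ otherwise. Then (A1) is clear.

For (A2), cut each path in $nA$ after every $\ell-1$ steps. There are at most $Cn/\ell$ pieces. Each lies in a cube of side $\ell$ inside $nA$, and has at most $\ell^d$ possible endpoints given its starting point. Hence on $\cE_{\ell,\delta}(A,g,b)$,
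\[L^\phi(u,v)\leq g_n(v)-g_n(u)+Cn\big(\delta+\ell^{-1}\log\ell+o(1)\big)\qquad\text{for all }u\leq v\text{ in }nA,\]
where $o(1)$ comes from the uniform continuity of $\phi$. The same holds with $\phi$ and $b$ replaced by $0$. The remaining weight $\omega_0$ is independent of these events, and (A2) follows.

For (A3), let $h(v)=\omega_0+\phi(0)+L^\phi(0,v)$, so that $h(v)\leq F_n^\phi-L^\phi(v,n\xi)$. Take $r=\e/4$. The points within distance $rn$ of $nz_0^\e=\e n\xi/2$ have norm $O(\e n)$, and they lie in a cone as in Lemma \ref{lem:connect}(ii) which does not depend on $\e$. The same holds at the other endpoint. For small $\e$, that lemma with $y=\eta n/2$ and a union bound give the last two inequalities in (a). For $v\in nB_{\e/2}$, both $v$ and $n\xi-v$ lie in a cone depending on $\e$. Taking for $y$ a large multiple of $n$ gives $|h|\leq C_0n$.

Next, $\partial_ih(v)\geq-\omega_{v+e_i}^--\|\phi\|_\infty$. Since $\Lambda$ is finite, $\log\E e^{\lambda(\omega^--C)_+}\to0$ as $C\to\infty$, for each $\lambda$. Choosing first $\lambda$ and then $C$ large, we see that $\sum_{v\in nB}(\omega_v^--C)_+\leq\tau n^d/d$ outside an event of probability $e^{-2Mn^d}$. This gives the second bound in (b). The first follows by writing $|\partial_ih|=\partial_ih+2(\partial_ih)^-$ and telescoping.

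For (c), let $\e'$ be small, and let $\mathcal B_Q$ be the event that $L(u,v)\leq-\delta\ell/8$ for some $u,v\in Q$ with $v-u\in[\e'\ell,2\e'\ell]^d$. By Lemma \ref{lem:connect}(ii), it has probability at most $e^{-M'\ell^d}$. Suppose that $h$ is $\gamma$-flat on $Q$ with slope $p$, where $\gamma$ is small compared with $\delta\e'^d$. Then every box in $Q$ with sides at least $\e'\ell$ contains a point where $h$ is within $\delta\ell/8$ of the approximating affine function. Given $u\leq v$ in $Q^\delta$, choose such points $u',v'$ with $u-u'$ and $v'-v$ in $[\e'\ell,2\e'\ell]^d$. Outside $\mathcal B_Q$, for large $n$,
\begin{align*}
L(u,v)&\leq L(u',v')+\frac{\delta\ell}4\leq h(v')-h(u')-b(z_Q)\cdot(v'-u')+\frac{\delta\ell}3\\
&\leq(p-b(z_Q))\cdot(v-u)+\delta\ell ,
\end{align*}
provided that $\e'(R_1+\|b\|_\infty)$ is small compared with $\delta$. This proves (A3).

\subsection{Proof of part (i)}
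Write $J_\phi$ for $J$. If $x>x_{\min}+|\xi|_1\|\phi\|_\infty$, we can force $F_n^\phi\leq nx$ by requiring all weights to lie below a suitable constant. This has probability at least $e^{-Cn^d}$. By \eqref{eq:twosided}, the convex function $J_\phi$ is finite on this range, and hence continuous there. So \eqref{eq:twosided} gives
\begin{equation}\label{eq:field}
\lim_{n\to\infty}\frac{-1}{n^d}\log\P[F_n^\phi\leq nx]=J_\phi(x).
\end{equation}
For $\phi=0$ this is \eqref{eq:var}, because Proposition \ref{prop:var} identifies \eqref{def:sigma} with \eqref{def:sigma2}.

The law of large numbers and continuity give $I(x)=0$ for $x\geq f$. If $x<y<f$, Lemma \ref{lem:connect}(i) shows that $\P[\Xi_{\lfloor\rho n\rfloor}\geq(y-x)n]\leq e^{-n^d}$ for small $\rho$. Together with Lemma \ref{lem:ends}, this gives $I(x)>0$.

\subsection{Proof of part (ii)}
Put $G(t)=-\log\P[\omega\leq-t]$ for $t>0$, $G(0)=0$, and $G^*(\lambda)=\sup_{t\geq0}(\lambda t-G(t))$. For a step function $t:(0,1)\to[0,\infty)$, let $\mathcal G(t)=\int_0^1s^{d-1}G(t(s))\,ds$. We claim that for all $y,\delta>0$, some step function has $\int t\geq y$ and $\mathcal G(t)\leq\delta$.

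Suppose not. Cutting $(0,1)$ into intervals on which $t$ has integral $y$, we get $\mathcal G(t)\geq\mu\int t-\delta$ for every step function, where $\mu=\delta/y$. Optimize over $t(s)$ in a finite set of values, and let this set increase to the non-negative rationals. This yields
\[\int_0^1s^{d-1}G^*(\mu s^{1-d})\,ds\leq\delta .\]
Integrating the tail of $\omega^-$ gives $\E e^{\lambda\omega^-/2}\leq1+e^{G^*(\lambda)}$, so $\Lambda(\lambda/2)\leq G^*(\lambda)+\log2$. Then \eqref{eq:test2} holds, contrary to our assumption. The claim follows.

Now fix $x$ and $\delta$. Choose $C\geq0$ with $-|B|\log\P[\omega\leq C]\leq\delta$, and take $t$ as in the claim with $y>|\xi|_1(C+\log d)-x$. Require $\omega_v\leq-t(|v|_1/n)$ at those $v\in nB$ with $0<|v|_1<n$ and $t(|v|_1/n)>0$, and $\omega_v\leq C$ at all other $v\in nB$. This has probability at least $e^{-(2\delta+o(1))n^d}$. Every path crosses every level, so it forces $F_n\leq nx$ for large $n$.\qed

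\section{Proof of Theorem \ref{thm:KPZ}}\label{sec:KPZ}
\subsection{Rescaling}
Take any sequence $\beta=\beta_k\to0$. Choose even integers $w=w_k\sim1/(2\beta^2)$ such that every fixed integer divides $w$ for large $k$, and put $N=w^2$. We use the time coordinate $v_1+v_2$ and the space coordinate $v_1-v_2$, so that paths become simple random walk trajectories. For sites $X,X'$ at times $s<s'$, let
\[K(X,X')=\frac w2\,2^{-(s'-s)}\sum_{\pi:X\to X'}\exp\Big(\sum_{v\in\pi\setminus\{X\}}(\beta\omega_v-\lambda_\beta)\Big).\]
A point $u=(t,a)$ of a coarse lattice $\Z^2$ stands for the window $W_u$, which consists of the $w/2$ sites $(tN,y)$ with $y$ even and $aw\leq y<(a+1)w$. For an intermediate coarse time $t$,
\begin{equation}\label{eq:CK}
K(X,X'')=\sum_a\ \avg_{X'\in W_{(t,a)}}K(X,X')K(X',X'').
\end{equation}
Let $K^{\geq D}$ be the contribution of the paths whose range has length at least $Dw$. For a duration $tN$ with $t\geq1$, the reflection principle and the Gaussian bound on binomial probabilities give
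\begin{equation}\label{eq:annealed}
\E K^{\geq D}(X,X')\leq Ce^{-cD^2/t},\qquad D\geq0 .
\end{equation}
All constants in this section are independent of $k$.

For a coarse box $S=[t_-,t_+]\times[a_-,a_+]$, let $K_S$ be the contribution of the paths which stay in $a_-w\leq y<(a_++1)w$. Let $\cF_S$ be generated by the weights in this strip at times in $(t_-N,t_+N]$. We set
\[U_S(u,v)=\log\avg_{X\in W_u,\,X'\in W_v}K_S(X,X')\]
if $v$ is strictly later than $u$, and $U_S(u,v)=-\infty$ otherwise. The role of $F_n$ is played by
\[F_{n,k}=\log K\big((0,0),(nN,0)\big).\]
Let $x$ range over a bounded open interval in $(-\infty,-\frac1{24})$. We take $B=[0,1]\times[-\Theta,\Theta]$, with $\Theta\geq1$ large in terms of this interval, and
\[z_0=(0,0),\qquad z_1=(1,0),\qquad\cC=[0,\infty)\times\{0\},\qquad b=0 .\]
Condition (A1) is clear.

\subsection{Verification of (A2)}
Let $g$ be Lipschitz on $A$, where $A$ is $B$ or $[0,1]^2$, and let $\rho$ be small in terms of its Lipschitz constant. Divide coarse time into slabs of duration $s=\lfloor\rho\ell\rfloor$, separated by layers of duration $1$. Among the inequalities defining $\cE_{\ell,\delta}(A,g,0)$, keep those in which $u$ and $v$ lie at the initial and the final time of the same slab. They define a larger event $\cE'$, which we may assume to have positive probability. It is an intersection of independent decreasing events, one for each slab. Write $\E'$ for the expectation given $\cE'$. Under this conditioning the slabs and layers remain independent, and \eqref{eq:annealed} remains true by Harris' inequality.

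Let $u$ lie at the initial time of a slab, and consider the paths in $nA$ which cross the slab from $W_u$. Those with range shorter than $\ell w/4$ all lie in one cube $S\subset nA$ of side $\ell$, so they are controlled by $\cE'$. For the others we use \eqref{eq:annealed}. Summing over $v\in nA$ at the final time, we obtain for large $\ell$
\begin{equation}\label{eq:slab}
\sum_ve^{g_n(u)-g_n(v)}\,\E'e^{U_{nA}(u,v)}\leq\ell e^{\delta\ell}+C\sum_{D\geq0}e^{C(s+D)-c\max(\ell,D)^2/s}\leq e^{2\delta\ell}.
\end{equation}
For any $u$, summing over the $v$ which are $t\geq1$ time units later, \eqref{eq:annealed} also gives
\begin{equation}\label{eq:layer}
\sum_ve^{g_n(u)-g_n(v)}\max_{X\in W_u,\,X'\in W_v}\E'K(X,X')\leq e^{Ct}.
\end{equation}

Now take $X\in W_u$ and $X'\in W_v$, where $u,v\in nA$ and $v$ is later than $u$. Decompose $K_{nA}(X,X')$ by \eqref{eq:CK} at both ends of each slab lying strictly between their times. Bound the remaining pieces by \eqref{eq:layer}. They are unit layers and at most two pieces of duration $O(\ell)$. That bound is uniform within windows, so the kernels of the slabs enter only through their window averages, and \eqref{eq:slab} applies to them. With $\delta=\rho\eta/10$, for large $\ell$ and then large $n$,
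\[\log\E'K_{nA}(X,X')\leq g_n(v)-g_n(u)+C\ell+(C+2\delta\ell)\frac ns\leq g_n(v)-g_n(u)+\frac{\eta n}2 .\]
Markov's inequality and a union bound over $u,v$ give the first part of (A2). For the second part we must add the paths which leave $nB$. By \eqref{eq:annealed}, their conditional mean is at most $Ce^{-c\Theta^2n}=o(e^{nx})$, and Markov's inequality applies again.

\subsection{Negative moments}
We need a substitute for Lemma \ref{lem:connect} which is uniform in $\beta$. Consider a simple random walk bridge with $m\leq N$ steps and displacement $y$, where $m$ and $y$ are even and $|y|\leq m/2$. By Stirling's formula, this displacement has probability at least $cm^{-1/2}e^{-Cy^2/m}$. Also, each half of the bridge has a bounded density with respect to the walk with drift $y/m$. By Kolmogorov's inequality, the bridge therefore stays in a tube of width $C\sqrt m$ around its chord with probability at least $1/2$. Let $\mathcal W$ be the mean of $\exp\sum(\beta\omega_v-\lambda_\beta)$ over the bridge conditioned to stay in this tube, with the initial site omitted from the sum.

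\begin{lemma}\label{lem:bridge}
For large $k$ and all $\lambda\geq0$, we have $\log\E\mathcal W^{-\lambda}\leq C\lambda+C\lambda^2\beta^2\sqrt m$.
\end{lemma}
\begin{proof}
We use an argument from \cite{MF,CTT}. Two independent walks with drift $y/m$ meet at time $j$ with probability at most $C/\sqrt j$. The number $\mathcal R$ of their meetings up to time $m$ thus satisfies $\E\binom{\mathcal R}i\leq(C\sqrt m)^i/\Gamma(1+i/2)$. So each exponential moment of $\mathcal R/\sqrt m$ is bounded uniformly in $m$ and $y$. By the bounded densities and the Cauchy--Schwarz inequality, the same holds for two conditioned bridges.

Since $\lambda_{2\beta}-2\lambda_\beta\leq C\beta^2$ and $\beta^2\sqrt m\leq1$, we get
\[\E\mathcal W^2=\E e^{(\lambda_{2\beta}-2\lambda_\beta)\mathcal R}\leq C,\qquad\E|\nabla_\omega\mathcal W|^2=\beta^2\E\big[\mathcal Re^{(\lambda_{2\beta}-2\lambda_\beta)\mathcal R}\big]\leq C\beta^2\sqrt m .\]
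As $\E\mathcal W=1$, the Paley--Zygmund and Markov inequalities show that, with probability at least $c$, both $\mathcal W\geq1/2$ and $|\nabla_\omega\log\mathcal W|^2\leq\nu:=C\beta^2\sqrt m$.

The function $\log\mathcal W$ is convex in $\omega$. Each such environment is therefore at Euclidean distance at least $s/\sqrt\nu$ from the convex set $\mathcal A=\{\log\mathcal W\leq-\log2-s\}$. For independent, uniformly bounded variables and a convex set $\mathcal A$, Talagrand's inequality \cite{Ta} states that $\P[\mathcal A]\,\P[\dist(\omega,\mathcal A)\geq t]\leq e^{-ct^2}$. Hence $\P[\mathcal A]\leq Ce^{-cs^2/\nu}$. Integrating in $s$ gives $\E\mathcal W^{-\lambda}\leq2^\lambda(1+C\lambda e^{C\lambda^2\nu})$, and the lemma follows.
\end{proof}

Gaussian tails are not enough for our purpose. By letting the paths spread out, we now make the coefficient of $\lambda^2$ arbitrarily small, uniformly in the duration.

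\begin{lemma}\label{lem:connect2}
For all $D,M>0$ there is $C$ such that the following holds for large $k$. Let $X,X'$ be sites at coarse times differing by $t\geq1$, at spatial distance at most $Dtw$. Let $\widetilde K(X,X')$ be the contribution of the paths which stay within spatial distance $Ctw$ of $X$. Then
\[\log\E\widetilde K(X,X')^{-\lambda}\leq Ct\lambda+\lambda^2/M,\qquad\lambda\geq0 .\]
\end{lemma}
\begin{proof}
We may take $X=(0,0)$ and $X'=(tN,y)$. Fix a large integer $q$, and divide the time interval into $P=tq^2$ steps of length $m=N/q^2$. Put $j_0=\lfloor P/N\rfloor$ and
\[\psi_j=\sqrt m\,P^{1/3}\big(\min(j,P-j)^{2/3}-j_0^{2/3}\big)_+ .\]
Let $s$ be uniform on $[0,1]$. Given $s$, choose $y_j$ for $0<j<P$ independently and uniformly among the $\sqrt m/2$ even integers in $jy/P+s\psi_j+[0,\sqrt m)$. Set $y_0=0$ and $y_P=y$.

With $i=\min(j-1,P-j)$, we have
\[|\psi_j-\psi_{j-1}|\leq\sqrt m\,\min\big(N,P/(i+1)\big)^{1/3}.\]
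Hence $|y_j-y_{j-1}|\leq m/2$ for large $k$, uniformly in $t$, and $\sum_j(y_j-y_{j-1})^2/m\leq C_DP$. Let $\mathcal W_j$ be the variable of Lemma \ref{lem:bridge} for the $j$-th step. All the tubes lie within distance $(D+Cq)tw$ of $X$.

For fixed $s$, sum over the $(\sqrt m/2)^{P-1}$ choices of the $y_j$. This number, together with the prefactor $w/2$, compensates the factors $m^{-1/2}$ in the transition probabilities up to $e^{-CP}$. Applying Jensen's inequality and then averaging over $s$, we obtain
\begin{equation}\label{eq:chain}
\log\widetilde K(X,X')\geq-C_DP+\sum_{j=1}^P\avg\log\mathcal W_j ,
\end{equation}
where the average is over $s$ and the $y_j$. The terms of the sum are independent.

At most $4j_0$ steps have $i<2j_0$. For these we use the boundedness of $\omega$, which gives $\log\mathcal W_j\geq-C\beta m$. Their total is at least $-C\beta P$. For any other step, a given site lies in the $j$-th tube with probability at most $\bar\vartheta_j$, where $\bar\vartheta_j=1$ if $i=0$, and otherwise
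\[\bar\vartheta_j=\frac{C\sqrt m}{\min(\psi_{j-1},\psi_j)}\leq CP^{-1/3}i^{-2/3}.\]
By \eqref{eq:Finner} and Lemma \ref{lem:bridge},
\[\log\E e^{-\lambda\avg\log\mathcal W_j}\leq C\lambda+C\lambda^2\bar\vartheta_j\beta^2\sqrt m .\]
Now $\sum_j\bar\vartheta_j\leq C$ and $\beta^2\sqrt m\leq1/q$. So \eqref{eq:chain} gives the bound $C_Dq^2t\lambda+C\lambda^2/q$, with $C$ independent of $q$. It remains to take $q\geq CM$.
\end{proof}

By H\"older's inequality, the same bound holds for $\log\E e^{-\lambda Y}$ if $Y$ is any average of such variables $\log\widetilde K(X,X')$ with the same $t$. The averaging measure may be random, provided that it is independent of the weights involved. Consequently,
\begin{equation}\label{eq:tail}
\P[Y\leq-y]\leq e^{-My^2/16}\qquad\text{for }y\geq2Ct .
\end{equation}

\subsection{Verification of (A3)}
Define
\[h_0(v)=\avg_{X\in W_v}\log K((0,0),X),\qquad G(u,v)=\avg_{X\in W_u,\,X'\in W_v}\log K(X,X').\]
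By \eqref{eq:CK} and Jensen's inequality,
\begin{equation}\label{eq:super}
h_0(v)\geq h_0(u)+G(u,v),\qquad F_{n,k}\geq h_0(v)+\avg_{X\in W_v}\log K(X,(nN,0)).
\end{equation}
We take $h(t,a)=\avg_{|a'-a|\leq a_0}h_0(t,a')$, where the integer $a_0$ will depend on $\tau$.

Property (a), with $r=\e/4$, follows from \eqref{eq:super} and \eqref{eq:tail}. Near the two endpoints, the durations are at most $\e n$ and we can take $D=2$ and $y=\eta n$, if $\e$ is small. For the bound $|h_0|\leq C_0n$ on $nB_{\e/4}$, we let $D$ depend on $\e$ and take for $y$ a large multiple of $n$. The constant $C_0$ does not depend on $a_0$.

For (b), let $T(u)$ be the sum of $G(u',v')^-$ over all pairs $u',v'$ at consecutive times within sup-distance $a_0+1$ of $u$. Let $T_0(u)$ be the same sum for $a_0=0$. By Lemma \ref{lem:connect2}, these fields are dominated by fields which depend on the environment within a bounded coarse distance and have Gaussian upper tails, uniformly in $k$. By \eqref{eq:Finner} and Chebyshev's inequality, outside an event of probability $e^{-2Mn^2}$,
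\[\sum T_0\leq Cn^2,\qquad\sum(T-C')_+\leq\tau n^2/4,\]
where $C'$ may depend on $a_0$ but $C$ does not. Put $\Delta(t,a)=h_0(t+1,a)-h_0(t-1,a)$. Then $\Delta\geq-T_0$, so telescoping gives $\sum\Delta_+\leq Cn^2$, again with $C$ independent of $a_0$.

By \eqref{eq:super}, any two values $h_0(t,a')$ with $|a'-a|\leq a_0+1$ differ by at most $(\Delta+T)(t,a)$. Hence
\[\partial_th\geq-T,\qquad|\partial_ah|\leq\frac{\Delta_++T}{2a_0+1},\qquad\dist(\nabla h,\cC)\leq2T+\frac{\Delta_+}{2a_0+1}.\]
For large $a_0$, this gives the second bound in (b). The first follows by telescoping $\partial_th$.

For (c), let $u,v\in Q^\delta$ with $U_Q(u,v)>-\infty$. Let $\langle\cdot\rangle$ be the average over $(X,X')\in W_u\times W_v$ with weights proportional to $K_Q(X,X')$. Suppose that $u-u'$ and $v'-v$ lie in $[\e'\ell,2\e'\ell]\times[-2\e'\ell,2\e'\ell]$. By \eqref{eq:CK} and Jensen's inequality,
\[G(u',v')\geq U_Q(u,v)+\avg_{X_0\in W_{u'}}\langle\log K_Q(X_0,X)\rangle+\avg_{X_1\in W_{v'}}\langle\log K_Q(X',X_1)\rangle .\]
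Let $\mathcal B_Q\in\cF_Q$ be the event that, for some such $u,v,u',v'$, one of the last two terms is at most $-\delta\ell/8$. The measure $\langle\cdot\rangle$ depends only on the weights between the times of $u$ and $v$. Also, $K_Q\geq\widetilde K$ in these two terms if $\e'$ is small. So \eqref{eq: tail}, with a large constant in the role of $M$ and then a small $\e'$, gives $\P[\mathcal B_Q]\leq e^{-M'\ell^2}$ for large $\ell$.

Outside $\mathcal B_Q$, \eqref{eq:super} gives $U_Q(u,v)\leq h_0(v')-h_0(u')+\delta\ell/4$. Once $\e'\ell\geq a_0$, we can average over spatial shifts and replace $h_0$ by $h$, provided that the spatial components of $u-u'$ and $v'-v$ are at most $\e'\ell$ in absolute value. If $h$ is $\gamma$-flat with $\gamma$ small compared with $\delta\e'^2$, we can choose such $u',v'$ at which $h$ is within $\delta\ell/8$ of the approximating affine function. Then
\[U_Q(u,v)\leq p\cdot(v-u)+\delta\ell/2+CR_1\e'\ell,\]
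and (c) follows for small $\e'$.

\subsection{Exchange of limits}
Proposition \ref{prop:var} now gives \eqref{eq:twosided} for $F_{n,k}$. Its range of validity in $k$ does not depend on $n$, so we may take the two limits in either order.

First fix $n$. We have $\sqrt2\beta N^{1/4}\to1$. The theorem of Alberts, Khanin and Quastel \cite{AKQ} (see also \cite{CSZ}) states that, in this scaling, $K((0,0),(nN,0))$ converges in distribution to $\mathcal Z(n,0)$. Let $k\to\infty$ in \eqref{eq:twosided}, then let $n\to\infty$ and use \eqref{eq:Tsai} with $n=2t$. This gives
\[J(x_+)\leq\tfrac14\Phi\big(-2x-\tfrac1{12}\big)\leq J(x_-)\qquad\text{for }x_-<x<x_+ .\]
Since $\Phi$ is continuous, $J(x)=\frac14\Phi(-2x-\frac1{12})$ on our interval.

Now fix $k$ instead. Up to a term which is bounded in $n$, the variable $F_{n,k}$ equals $\log Z_{nN/2}-nN(\log2+\lambda_\beta)$. By Theorem \ref{thm:main},
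\[\lim_{n\to\infty}\frac{-1}{n^2}\log\P[F_{n,k}\leq nx]=\frac{N^2}4I_\beta\Big(2\log2+2\lambda_\beta+\frac{2x}N\Big).\]
By \eqref{eq:twosided}, the right side tends to $J(x)$ along the ultrafilter. Put $x=-\frac1{24}-\frac\zeta2$. As $I_\beta$ is monotone and $\Phi$ is continuous, we may replace $1/N$ by the equivalent quantity $4\beta^4$. The sequence $\beta_k$ was arbitrary, so Theorem \ref{thm:KPZ} follows.\qed

\section{Proof of Theorem \ref{thm:heavy}}\label{sec:heavy}
The sequence $S_n$ converges if $\alpha<d$, and is asymptotic to a multiple of $\log n$ if $\alpha=d$. In both cases $n^\alpha S_n^{1-\alpha}=o(n^d)$.

For the upper bound on the probability, let $0<c_1<c$ and $\Upsilon(\lambda)=\sup_{t\geq0}(\lambda t-c_1t^\alpha)$. This function is homogeneous of degree $\alpha/(\alpha-1)$. Since $\E e^{c_1(\omega^-)^\alpha}<\infty$, we have $\Lambda\leq\Upsilon+C$. Also $\Lambda(\lambda)\leq\lambda\Lambda(1)$ for $\lambda\leq1$. Thus $\Lambda(\lambda)\leq\Upsilon(\lambda)+C\lambda$ for all $\lambda\geq0$, and
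\[\log\E e^{\lambda\Xi_R}=2\sum_{j=0}^RN_j\Lambda(\lambda/N_j)\leq S_R\Upsilon(\lambda)+2C(R+1)\lambda .\]
Optimizing in $\lambda$ gives $\P[\Xi_R\geq y+2C(R+1)]\leq\exp(-c_1y^\alpha S_R^{1-\alpha})$. Fix a small $\eta>0$. Apply Lemma \ref{lem:ends} at the level $f-\eta$, with $\rho$ so small that $2C\rho<\eta$. We obtain
\[\P[F_n\leq nx]\leq\exp\Big(-c_1(f-x-2\eta)^\alpha n^\alpha S_{\lfloor\rho n\rfloor}^{1-\alpha}\Big)+e^{-c'n^d}.\]
Since $S_{\lfloor\rho n\rfloor}\sim S_n$, letting $\eta\to0$ and $c_1\to c$ gives the required bound.

For the lower bound, let $R=\lfloor n^{\alpha/d}/\log^2n\rfloor$. Then $S_R\sim S_n$ and $R^d=o(n^\alpha S_n^{1-\alpha})$. Put $y=(f-x+2\eta)n$ and $t_j=yN_j^{-1/(\alpha-1)}/S_R$, so that $2\sum_{j\leq R}t_j=y$. Let $\mathcal A$ be the event that $\omega_v\leq-t_j$ and $\omega_{n\xi-v}\leq-t_j$ whenever $v\geq0$ and $|v|_1=j\leq R$. For $c_2>c$, we have $\P[\omega\leq-t]\geq e^{-c_2t^\alpha-C}$ for all $t\geq0$. Therefore
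\[\P[\mathcal A]\geq\exp\big(-c_2y^\alpha S_R^{1-\alpha}-CR^d\big).\]
Let $L^*$ be the maximum of $L(u,u')$ over $u\leq u'$ in $nB$ with $|u|_1=R$ and $|n\xi-u'|_1=R+1$. It is independent of $\mathcal A$. Moreover, $L^*\leq F_n+2(R+1)\max_{v\in nB}\omega_v^-$, and the last maximum is at most $\log n$ with probability tending to $1$. So $\P[L^*\leq(f+\eta)n]\to1$. On the intersection of this event with $\mathcal A$,
\[F_n\leq L^*-y+2(R+1)\log d\leq nx\]
for large $n$. Letting $\eta\to0$ and $c_2\to c$ completes the proof.\qed

\section{Proof of Theorem \ref{thm:path}}\label{sec:path}
Here $x_{\min}=-\infty$, and $f<\infty$ because a log-concave law has exponential tails. Fix $x<f$. For $\phi\in C(B)$, put
\[\Psi_n(\phi)=\frac{-1}{n^d}\log\E\,(nx-F_n^\phi)_+ .\]
The expectation is at least $\P[F_n^\phi\leq nx-1]$. By H\"older's inequality, it is at most $C_qn\,\P[F_n^\phi\leq nx]^{1-1/q}$ for every $q>1$. Hence \eqref{eq:field} gives $\Psi_n(\phi)\to\Psi(\phi):=J_\phi(x)$.

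The free energy is convex in the weights, so $(nx-F_n^\phi)_+\prod_ve^{-V(\omega_v)}$ is log-concave in $(\omega,\phi)$. By Pr\'ekopa's theorem \cite{Pr}, which states that marginals of log-concave functions are log-concave, $\Psi_n$ is convex. The derivative of $F_n$ with respect to $\omega_v$ is the probability that the path visits $v$. Writing $D$ for the directional derivative at $0$, we therefore have
\begin{equation}\label{eq:ratio}
\int\phi\,d\mu_n=\frac{D\Psi_n(\phi)}{D\Psi_n(1)} .
\end{equation}

We next show that $s\mapsto\Psi(s\phi)$ is differentiable at $0$. Let $\widehat\E$ be the expectation for the probability measure proportional to $(nx-F_n)_+\,d\P$, and let $V_2(t)=\sup_{|s|\leq1}V''(t+s)$. Assume $\|\phi\|_\infty\leq1$ and $|s|\leq1$. Shifting the integration variables and applying Jensen's inequality gives
\[\Psi_n(s\phi)-\Psi_n(0)\leq n^{-d}\,\widehat\E\sum_{v\in nB}\big(V(\omega_v-s\phi(v/n))-V(\omega_v)\big).\]
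Adding the same inequality for $-s$, we get
\[\Psi_n(s\phi)+\Psi_n(-s\phi)-2\Psi_n(0)\leq s^2n^{-d}\,\widehat\E\sum_{v\in nB}V_2(\omega_v).\]
Since $\Psi_n(0)$ is bounded, the Cauchy--Schwarz inequality gives $\widehat\E\exp(c\sum_vV_2(\omega_v))\leq e^{Cn^d}$ for a small $c>0$. By Jensen's inequality, the right side above is then at most $Cs^2$, uniformly in $n$. So the convex function $s\mapsto\Psi(s\phi)$ is differentiable at $0$, and convexity implies $D\Psi_n(\phi)\to D\Psi(\phi)$.

For a constant field $s$ we have $\Psi(s)=I(x-s|\xi|_1)$. Thus $I$ is differentiable at $x$ and $D\Psi(1)=-|\xi|_1I'(x)$. This is positive, because $I$ is convex and $I(x)>0=I(f)$. By \eqref{eq:ratio}, $\mu_n$ converges weakly to a probability measure $\mu$, with $\int\phi\,d\mu=D\Psi(\phi)/D\Psi(1)$.

It remains to prove absolute continuity. The weights are unbounded below, so the event in \eqref{def:sigma} can be forced with probability at least $e^{-C\ell^d}$, for every $p$. Hence the convex function $\sigma$ is finite and locally Lipschitz. Given $\eta>0$, choose $g$ admissible in \eqref{eq:var} with $\int_B\sigma(\nabla g)\leq I(x)+\eta$. For continuous $0\leq\phi\leq1$, convexity gives
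\[D\Psi(\phi)\leq\Psi(\phi)-\Psi(0)\leq\eta+\int_B\big(\sigma(\nabla g-\phi c_0)-\sigma(\nabla g)\big)\leq\eta+C_\eta\int_B\phi .\]
It follows that $\mu$ vanishes on compact sets of Lebesgue measure zero. By inner regularity, it is absolutely continuous.\qed

\end{document}
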